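\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Skel}{\operatorname{Skel}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\ve}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Which Weinstein manifolds admit arboreal skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}

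\begin{document}

\begin{abstract}
We characterize in homotopy theoretic terms the Weinstein manifolds of finite type which admit an arboreal skeleton. In dimension $2n$ they are those which are stably polarized away from a codimension two Maslov defect carried by a closed $(n-1)$-manifold. It follows that every Weinstein manifold of dimension at most six is arborealizable, that $\cI$-structures are not sufficient from dimension eight on, and that from dimension sixteen on no tangential structure characterizes arborealizability. We also answer a question of Ward, and determine which complements of smooth anti-canonical divisors in projective space are arborealizable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $X$ be a Weinstein manifold of finite type and dimension $2n$. We call $X$ \emph{arborealizable} if its Weinstein structure is homotopic to one with an arboreal skeleton. As in \cite{AGEN2}, the skeleton may have boundary.

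By a theorem of \'Alvarez-Gavela, Eliashberg and Nadler \cite{AGEN2}, a polarization is sufficient for $X$ to be arborealizable. By a theorem of \'Alvarez-Gavela, Large and Ward \cite{AGLW}, an $\cI$-structure is necessary, so that $c_{2k+1}=c_1c_{2k}$ in $H^*(X;\bZ[\frac12])$. Both papers ask whether an $\cI$-structure is sufficient, and \cite{AGLW} asks whether arborealizability has any homotopy theoretic description. We answer the first question negatively and the second positively.

A stable polarization of $X$ is a nullhomotopy of the composition
\[ \kappa: X \xrightarrow{TX} BU \to B(U/O). \]
Let $\mu:S^1\to U/O$ be the Maslov loop $e^{i\phi}\mapsto e^{i\phi/2}\bR$, and let $\iota:S^2\to B(U/O)$ be its adjoint.

\begin{definition}\label{def:A}
A \emph{defect presentation} $(W,H)$ of $X$ consists of:
\begin{enumerate}
\item finite complexes $W$ and $H$, a map $H\times S^1\to W$, and a homotopy equivalence
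\[ X\simeq W\cup_{H\times S^1}(H\times D^2); \]
\item a homotopy $\kappa\simeq\iota\circ f$, where $f:X\to D^2/S^1=S^2$ collapses $W$ and projects $H\times D^2$ to $D^2$.
\end{enumerate}
The homotopy restricts to a stable polarization $\xi$ over $W$. An \emph{$\cA$-structure} is a defect presentation in which $H$ is a closed smooth $(n-1)$-manifold $M$, and the real bundle $\xi|_{M\times 1}$ is stably isomorphic to $TM$.
\end{definition}

We allow $M$ to be disconnected or empty. The empty case is that of a polarization.

\begin{theorem}\label{thm:main}
$X$ is arborealizable if and only if it admits an $\cA$-structure.
\end{theorem}

This is an h-principle: arborealizability depends only on $n$, on the homotopy type of $X$, and on the stable class of $TX$. Its first consequence strengthens the obstruction of \cite{AGLW}.

\begin{corollary}\label{cor:obs}
If $X$ is arborealizable, then $\kappa$ factors up to homotopy through $\iota:S^2\to B(U/O)$. Consequently $[TX]-[\overline{TX}]=[(\det TX)^2]-1$ in $K(X)$, and for all $k\geq1$ we have, in integral cohomology,
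\[ 2c_{2k+1}=2c_1c_{2k}, \qquad 2c_1c_{2k-1}=0. \]
\end{corollary}

\begin{example}\label{ex:cubic}
The complement $X$ of a smooth cubic in $\bP^4$ has $2c_1^2\neq0$, so it is not arborealizable. It has an $\cI$-structure, as does every Weinstein manifold of dimension at most ten \cite[Proposition 3.1]{Wa}. The products $X\times\bC^k$ give such examples in every dimension $2n\geq 8$.
\end{example}

In the other direction we obtain the following existence results.

\begin{corollary}\label{cor:exist}
\begin{enumerate}
\item[(a)] If $X$ has the homotopy type of a finite complex of dimension $d$, and $n\geq 2d-3$, then $X$ is arborealizable if and only if $\kappa$ factors through $\iota$.
\item[(b)] Every Weinstein manifold of dimension at most six is arborealizable.
\item[(c)] A Weinstein manifold of dimension eight is arborealizable if it is stably polarizable over its $3$-skeleton.
\end{enumerate}
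\end{corollary}

Part (a) applies to $X\times\bC^k$ for any $X$ once $k\geq n-3$, so Corollary \ref{cor:obs} gives the complete stable obstruction. Part (b) is sharp by Example \ref{ex:cubic}. Part (c) applies to Ward's eight-manifold homotopy equivalent to $S^4$, which has no spherical Fukaya category. It gives a positive answer to \cite[Question 1.2]{Wa}.

The manifold $M$ in Definition \ref{def:A} is not an artifact of the proof. No lifting problem for $X\to BU(n)$ can replace it.

\begin{theorem}\label{thm:notang}
For every $n\geq8$ there are Weinstein manifolds $X,X'$ of dimension $2n$ and a map $g:X'\to X$ with $g^*TX\cong TX'$, such that $X$ is arborealizable and $X'$ is not.
\end{theorem}

Finally, we settle the main family of examples considered in \cite{AGLW}.

\begin{theorem}\label{thm:div}
The complement of a smooth anti-canonical divisor in $\bP^n$ is arborealizable if and only if $n+1$ is a prime, twice a prime, or $8$.
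\end{theorem}

\subsection{Earlier work}

Arboreal singularities are due to Nadler \cite{Na}, and their local models were established in \cite{AGEN1}. Starkston \cite{St} arborealized all Weinstein manifolds of dimension four. The notion of an $\cI$-structure is due to Pardon, and the first obstructions to it were computed by Galatius; see \cite{AGEN2,AGLW}.

Our proof of necessity starts from the same local geometry as that of \cite{AGLW}, but retains two more pieces of information. The complex line in which the polarization degenerates is trivial, and the locus where it degenerates maps to a smooth hypersurface in the smooth pieces of the skeleton.

Our proof of sufficiency is a reduction to the polarized case, and does not give a new proof of that case. We use the theorem of \cite{AGEN2} in both its absolute and relative forms; see Theorem \ref{thm:AGEN}. We also use the calculus of Weinstein pairs of Avdek and Eliashberg \cite{Av,El}. Putting attaching spheres in product position is close in spirit to the adapted Legendrians of \cite{AGEN3}, and tilting a cone by a quadratic Hamiltonian is a device from \cite{AGEN1}. Unlike \cite{AGLW}, we do not treat manifolds of infinite type.

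\subsection{Structure of the article}

Section \ref{sec:A} develops the homotopy theory of defect presentations. Section \ref{sec:nec} extracts an $\cA$-structure from an arboreal skeleton, and Section \ref{sec:suf} proves the converse. Section \ref{sec:ex} contains the applications.

\section{$\cA$-structures}\label{sec:A}

\subsection{Definitions}

Two stable polarizations $\xi,\xi'$ differ by a map $\xi-\xi'$ to the infinite loop space $U/O$. Thus item (2) of Definition \ref{def:A} amounts to stable polarizations $\xi$ over $W$ and $\xi_H$ over $H\times D^2$, together with a homotopy from $\xi-\xi_H$ to the map $H\times S^1\to S^1\xrightarrow{\mu}U/O$. Reflecting $D^2$ reverses $\mu$, so the sign of $\mu$ is immaterial.

The map $U(n)/O(n)\to U/O$ is $n$-connected. Hence a stable polarization of a Weinstein domain is represented by a polarization, also relative to a Weinstein hypersurface in its boundary.

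\begin{definition}
Let $(W,H)$ be a defect presentation, let $H\subset H'$ be an inclusion of complexes, and suppose that the map $H\times1\to W$ is extended to $H'\times 1$. The associated \emph{enlargement} is $(W',H')$, where $W'$ is obtained by gluing $H'\times S^1$ to $W$ along $(H\times S^1)\cup(H'\times1)$.
\end{definition}

The new pushout is obtained from the old one by gluing $H'\times D^2$ along its deformation retract $(H\times D^2)\cup(H'\times1)$. The new map $f$ extends the old one. So an enlargement with $H'$ finite is again a defect presentation of $X$. Each $j$-cell added to $H$ adds one $(j+1)$-cell to $W$.

\begin{lemma}\label{lem:factor}
Let $(W,H)$ be a defect presentation. Suppose that $H\times1\to W$ factors up to homotopy through a compact $(n-1)$-manifold $M$, possibly with boundary, and that $\xi$ pulls back to the stable tangent bundle of $M$. Then $X$ admits an $\cA$-structure.
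\end{lemma}

\begin{proof}
The double $DM=\partial(M\times[0,1])$ retracts to $M$, and its stable tangent bundle is pulled back from $M$. Enlarge $H$ to the mapping cylinder of $H\to M\subset DM$.
\end{proof}

\begin{lemma}\label{lem:transv}
Suppose that $X$ is homotopy equivalent to a finite complex of dimension $d$, and that $\kappa$ factors through $\iota$. Then $X$ has a defect presentation with $\dim H\leq d-2$.
\end{lemma}

\begin{proof}
Make the map to $S^2$ simplicial. The preimage of a small disc in the interior of a $2$-simplex is a product $H\times D^2$.
\end{proof}

\subsection{A cohomological obstruction}

\begin{proposition}\label{prop:obs}
If $X$ has a defect presentation $(W,H)$, then the identities of Corollary \ref{cor:obs} hold. Moreover $2c_1\cup a=0$ for every cohomology class $a$ on $X$ which vanishes on $H$.
\end{proposition}

\begin{proof}
The infinite loop map $BU\to BU$, $E\mapsto E-\overline E$, is null on $BO$, so it factors through $B(U/O)$. Both it and $BU\to B(U/O)$ induce multiplication by $2$ on $\pi_2$, up to sign. Hence $S^2\xrightarrow{\iota}B(U/O)\to BU$ generates $\pi_2BU$.

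Therefore $[TX]-[\overline{TX}]=[L]-1$ for a line bundle $L$ pulled back by $f$. Taking first Chern classes gives $L\cong(\det TX)^2$. So $c(TX)=c(\overline{TX})(1+2c_1)$, and the homogeneous components of this equation are the stated identities. Finally, $2c_1$ vanishes on $W$ and $a$ vanishes on $H\times D^2$, so their product is zero.
\end{proof}

\subsection{Comparing presentations}

A \emph{map of presentations} $(W,H)\to(\overline W,\overline H)$ consists of maps $W\to\overline W$ and $H\to\overline H$ which commute with the attaching maps, up to a given homotopy, and induce a homotopy equivalence of pushouts. Neither map need be highly connected. Enlargement repairs this.

\begin{lemma}\label{lem:conn}
Let $(W,H)\to(\overline W,\overline H)$ be a map of presentations and let $k\geq0$. After finitely many enlargements, which add cells of dimension less than $k$ to $H$ and over which the map extends, $W\to\overline W$ is $k$-connected.
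\end{lemma}

\begin{proof}
Let $Z$ be the homotopy pullback of $W\to\overline W\leftarrow\overline H\times1$. A factorization $H\subset H'\to Z$ of the natural map gives an enlargement, together with an extension of the map of presentations. Consider the statement
\[ (P_j)\qquad W\to\overline W\text{ is $j$-connected and }H\to\overline H\text{ is $(j-1)$-connected.} \]
The statement $(P_0)$ holds, since $\pi_0W=\pi_0X=\pi_0\overline W$. We pass from $(P_j)$ to $(P_{j+1})$ by adding finitely many $j$-cells to $H$.

By $(P_j)$ the map $Z\to\overline H$ is $j$-connected, so $H\to Z$ is $(j-1)$-connected. Attach cells of dimension at least $j$ to $H$, possibly infinitely many, to obtain a weak equivalence $H_1\to Z$. Let $(W_1,H_1)$ be the enlargement and $Z_1$ the new pullback. The map $W\to W_1$ is $j$-connected, hence so are $Z\to Z_1$ and $H_1\to Z_1$. We may therefore repeat the process indefinitely, from now on with cells of dimension at least $j+1$.

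In the colimit, $H_\infty\to Z_\infty$ is a weak equivalence. Thus $H_\infty\times S^1\to\overline H\times S^1$ is a homotopy pullback both of $W_\infty\to\overline W$ and of $H_\infty\times D^2\to\overline H\times D^2$. By Mather's first cube theorem \cite{Ma}, these two maps are homotopy pullbacks of the map between the pushouts. That map is an equivalence, so $W_\infty\simeq\overline W$ and $H_\infty\simeq\overline H$. It follows that the enlargement by all the $j$-cells of $H_1\setminus H$ satisfies $(P_{j+1})$.

Finitely many of these cells suffice. Indeed, by $(P_j)$ the finite complexes $\overline H$ and $\overline W$ are obtained up to homotopy from $H$ and $W$ by attaching finitely many cells of dimension at least $j$ and $j+1$ respectively. The cells of these lowest dimensions lift to the enlargement. By compactness they lift to a finite part of it, and this part satisfies $(P_{j+1})$.
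\end{proof}

\section{Arboreal skeleta}\label{sec:nec}

\subsection{Geometry of arboreal singularities}\label{sec:geom}

We recall what we need from the local models; see \cite{AGEN1} and \cite[Section 3.4]{AGLW}. Near a point $x$, an arboreal Lagrangian $K$ has the form
\[ \bR^n\cup\Cone(\Lambda_1)\cup\dots\cup\Cone(\Lambda_p)\subset T^*\bR^n, \]
or, at a boundary point, is the product of such a model with a half-line. The tangent plane $T_x$ to the zero section is the \emph{root plane} at $x$.

Each $\Cone(\Lambda_i)$ is a finite union of smooth Lagrangians with corners, namely positive conormals of co-oriented hypersurfaces. They are all tangent at $x$ to one Lagrangian plane $P_i$, which we call a \emph{branch plane}. The intersection $Q_i=P_i\cap T_x$ is a co-oriented hyperplane in $T_x$, and the conormals of $Q_1,\dots,Q_p$ are linearly independent. The following can be read off from this description.
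\begin{enumerate}
\item[(L1)] If $y\to x$ within the zero section, then $T_y\to T_x$, and every branch plane at $y$ approaches one of the $P_i$, compatibly with co-orientations.
\item[(L2)] If $y\to x$ within $\Cone(\Lambda_i)\setminus\bR^n$, then $T_y$ and all the branch planes at $y$ approach $P_i$.
\end{enumerate}

\subsection{Existence of $\cA$-structures for arboreal skeleta}

\begin{theorem}\label{thm:nec}
If $X$ has an arboreal skeleton $K$, then $X$ admits an $\cA$-structure.
\end{theorem}

\begin{proof}
Fix a compatible almost complex structure. We construct $W$ inside the Lagrangian Grassmannian bundle of $TX|_K$, where it carries a tautological polarization.

Let $\widetilde K$ be the set of pairs $(y,\Pi)$ in which $\Pi$ is the root plane or a branch plane at $y$. By (L1) and (L2), $\widetilde K$ is compact, and $R=\{(y,T_y)\}$ is open in it. The space $R$ is the disjoint union of the smooth pieces of $K$. It is an $n$-manifold, possibly with boundary, on which the tautological polarization is $TR$.

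Let $B$ be the space of triples $b=(y,T_y,P)$ with $P$ a branch plane at $y$. Write $Q_b=T_y\cap P$, and let $\ell_b\in T_y$ be the unit normal to $Q_b$ given by the co-orientation. The Lagrangian planes containing $Q_b$ form a circle
\[ C_b(\theta)=Q_b\oplus\bR e^{i\theta}\ell_b,\qquad \theta\in\bR/\pi\bZ. \]
We have $T_y=C_b(0)$ and $P=C_b(\theta_b)$, for a continuous function $\theta_b\in(0,\pi)$. By (L1) the projection $B\to R$ is proper. By (L2), $\theta_b$ approaches $\{0,\pi\}$ as $b$ leaves every compact set. In particular $\{\theta_b=\pi/2\}$ is compact.

Choose a compact codimension zero submanifold $U\subset R$ whose relative interior contains the projection of this set, and whose frontier $M$ is a smooth hypersurface transverse to the strata of $K$. Put
\begin{align*}
H&=\{b \text{ over } M : \theta_b>\pi/2\},\\
B_-&=H\cup\{b\text{ over }R\setminus U:\theta_b>\pi/2\},\\
B_+&=H\cup(B\setminus B_-).
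\end{align*}
The sets $B_\pm$ are closed in $B$, and their intersection is the compact set $H$. Let $W$ be the union of $\widetilde K$ with the arcs $C_b([0,\theta_b])$ for $b\in B_+$ and the arcs $C_b([\theta_b,\pi])$ for $b\in B_-$. These arcs shrink to points as $b$ tends to infinity, so $W$ is compact. For $b\in H$ it contains the whole circle $C_b$. This gives a map $H\times S^1\to W$, $(b,e^{i\phi})\mapsto C_b(\phi/2)$.

Triangulate $K$ compatibly with its stratification and with $M$. Over each open simplex the planes and arcs vary continuously. By (L1) and (L2) they extend continuously to the closed simplex, where an arc may collapse to a point. Thus $H$, $W$ and $K'=W\cup(H\times D^2)$ are finite complexes.

Circles $C_b$ over the same point $y$ meet only in $T_y$, because the hyperplanes $Q_b$ are distinct. So every fibre of $K'\to K$ is a wedge of intervals and discs. By Smale's Vietoris theorem \cite{Sm}, $K'\to K$ is a homotopy equivalence. So is the inclusion $K\subset X$.

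Polarize $H\times D^2$ by the root planes $T_y$. Over $H\times S^1$ the tautological polarization differs from this one by a half-turn of the vector $\ell_b$ in its complex line. After one stabilization we can rotate $\ell_b$ into the new coordinate direction, so the difference is $\mu$. Hence $(W,H)$ is a defect presentation.

Finally, $H\times1\to W$ factors through $M\subset R\subset W$, and the tautological bundle on $M$ is $TR|_M=TM\oplus\bR$. Lemma \ref{lem:factor} completes the proof.
\end{proof}

\section{Arborealization}\label{sec:suf}

The plan is to cut out of $X$ a copy of $T^*M\times\bC$ which contains the defect. We do this along an explicit hypersurface, whose skeleton is positive and whose cone accounts for all the non-positive singularities. What remains is polarized. Weinstein surfaces are polarizable, so we assume $n\geq2$.

\subsection{Positive skeleta}

Let $K$ be arboreal and $x\in K$. A Lagrangian plane transverse to $T_x$ is the graph of a quadratic form on the cotangent fibre of the local model. It is transverse to $P_i$ when this form is nonzero on the conormal of $Q_i$. We call the plane \emph{positive} if the form is positive on all these conormals, with the overall sign convention of \cite{AGEN2}.

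In these terms, $K$ is positive exactly when it carries a polarization which is positive at every point. This is the \emph{canonical polarization} $\xi_\can$. It is unique up to homotopy, and it remains positive under small perturbations. The singularity $\bR^n\cup\Cone(\Lambda)$ is positive exactly when the vertical distribution $\nu$ of $S^*\bR^n$ is positive along $\Lambda$.

\begin{theorem}[{\cite[Theorem 1.5 and Remark 1.6]{AGEN2}}]\label{thm:AGEN}
Let $(W,F)$ be a Weinstein pair, with $F$ possibly empty, and let $\xi$ be a polarization of $W$. Suppose that $\Skel F$ is positive arboreal without boundary, and that $\xi$ restricts to its canonical polarization. Then, after a Weinstein homotopy fixed near $F$, the skeleton of the pair is positive arboreal, with canonical polarization homotopic to $\xi$. Besides $\Skel F$ it may have a smooth boundary $B$, which can be pushed out to give a pair $(W,F\sqcup T^*B)$.
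\end{theorem}

\subsection{Weinstein pairs}

We follow \cite[Sections 2 and 3]{El}, and write $\cong$ for deformation equivalence. The skeleton of a pair $(Z,F)$ is $\Skel Z\cup\Cone(\Skel F)$. Two pairs with the same hypersurface glue to a Weinstein domain $Z_0\cup_FZ_1$, whose skeleton is the union of the skeleta of the pairs. Homotopies of the pairs induce homotopies of the gluing.

The domain $F\times\bC$, with the two hypersurfaces $F\times\{\pm1\}$, is the stabilization $F\times T^*[0,1]$, and so is a unit for gluing. Suppose that $F\subset\partial Z$ is a Weinstein subdomain of $F'$. Put
\[ Z[F']=Z\cup_F(F'\times\bC), \]
which contains $F'$ in its boundary. If the embedding $F\subset\partial Z_0$ extends to $F'$, associativity of gluing gives
\begin{equation}\label{eq:assoc}
Z_0\cup_FZ_1\cong Z_0\cup_{F'}Z_1[F'].
\end{equation}
Absorbing the unit $F\times\bC$ shows that $Z[F']$ is obtained from $Z$ by attaching the handles of $F'\setminus F$, multiplied by $\bC$, along their attaching spheres in $\partial F\subset\partial Z$. Its homotopy type is the pushout of $Z\leftarrow F\to F'$.

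\begin{lemma}\label{lem:hp}
\begin{enumerate}
\item[(a)] Let $H$ be a Weinstein domain of dimension $2m$ and let $j\leq m$. Any map $S^{j-1}\to H$, with a stable trivialization of $TH$ along it, is realized by attaching a Weinstein $j$-handle.
\item[(b)] Let $F\subset\partial W$ be a Weinstein hypersurface which is a Weinstein subdomain of $F'$. Any extension to $F'$ of the inclusion $F\to W$ and of the stable isomorphism $TF\cong TW|_F$ is realized, up to homotopy and shrinking, by an embedding $F'\subset\partial W$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Weinstein domain of dimension $2m$ is $(m-1)$-connected relative to its boundary, and $U/U(m-1)$ is $(2m-2)$-connected. So the sphere in (a), and the successive cores of the handles of $F'\setminus F$ in (b), can be pushed into the boundary. There the stable data define formal isotropic immersions with framed conformal symplectic normal bundles.

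Gromov's h-principle \cite{EM} makes these genuine, relative to the given collars. Isotropic submanifolds have less than half the dimension of the contact manifold. So a generic perturbation makes them embedded, and disjoint from the part of the skeleton which is already embedded. Now apply the isotropic neighborhood theorem.
\end{proof}

\subsection{Splitting along the defect}

The pair $T^*D^2$ is $(\bC^2,T^*S^1)$, where $T^*S^1$ is the ribbon of the standard Legendrian unknot. By a \emph{splitting} of $X$ we mean a decomposition
\[ X\cong W\cup_{H\times T^*S^1}(H\times\bC^2), \]
with $H$ Weinstein of dimension $2n-4$. It exhibits $X$ as a homotopy pushout $W\cup(H\times D^2)$.

\begin{proposition}\label{prop:split}
For any defect presentation $(\overline W,\overline H)$ of $X$, there is a splitting for which the equivalence $g:X\to\overline W\cup(\overline H\times D^2)$ is homotopic to a map of presentations $(W,H)\to(\overline W,\overline H)$.
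\end{proposition}

\begin{proof}
We attach the handles of $X$ one at a time, maintaining the following. The completed manifold contains a region $H\times T^*D^2$ with Liouville form $\lambda_H+\zeta\,dz$. On this region $g$ has the form $(a,z)$ for a map $a:H\to\overline H$, and $g$ sends its complement to $\overline W$. We are free to shrink $D^2$ and rescale. At the end, the hypersurface over $\partial D^2$ is a splitting hypersurface in the sense of \cite{El}, with soul $H\times T^*S^1$.

Let $S\cong S^{k-1}$, with $k\leq n$, be the next attaching sphere. Generically it is transverse to $\{z=0\}$ and misses the isotropic set $\Skel H\times S_0^*D^2$. Away from $\Skel H\times S^*D^2$, the ideal boundary of the region is $\partial H\times T^*D^2$, with contact form $\alpha+\zeta\,dz$. So over a small disc
\[ S=\{(i_z(y),\,z,\,\zeta=-\alpha(\partial_zi_z(y))) : y\in S_0\}, \]
for a family of isotropic immersions $i_z:S_0\to\partial H$ of a closed $(k-3)$-manifold. Since $2(k-3)<2n-5$, we may assume that the $i_z$ are embeddings.

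Replace $i_z$ by $i_{\phi(z)}$, where $\phi$ is deformed from the identity to a map which collapses a neighborhood of $0$ to $0$. This is an isotropic isotopy of $S$. After shrinking the disc, $S$ meets the region in the product of $S_0\subset\partial H$ with the zero section $D^2$. We take the framing to be independent of $z$.

Now make $g$ transverse to $\overline H\times0$ on the core $D^k$, relative to $S$. After a homotopy, the preimage of $\overline H\times D^2$ is a product $\Sigma\times D^2$ with $\partial\Sigma=S_0$, on which $g$ has the form $(a,z)$. The handle $T^*D^k\times\bC^{n-k}$ contains $(T^*\Sigma\times\bC^{n-k})\times T^*D^2$, and over $D^2$ all the gluing data are products with $T^*D^2$. So the inductive statement holds near the new skeleton, and hence after completing, with $H$ replaced by the result of attaching $T^*\Sigma\times\bC^{n-k}$ along $S_0$.
\end{proof}

\subsection{The triangle hypersurface}

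Give $\bC=\{t+i\sigma\}$ a Weinstein form whose skeleton is an interval $J\supset[-1,3]$, and which equals $\sigma\,dt$ over $J$. Let $(Y,H)$ be a Weinstein pair, with standard neighborhood $H\times(-\ve,\ve)\subset\partial Y$ and contact form $\lambda_H+ds$.

The ideal boundary of $Y\times\bC$ contains three \emph{pages} $Y\times\{t=j,\ \sigma=+\infty\}$, for $j=0,1,2$. It also contains $H\times V$, where $V=(-\ve,\ve)\times\bC$ has contact form $ds+\sigma\,dt$ over $J$.

Fix Legendrian arcs $\gamma_{01},\gamma_{12},\gamma_{02}\subset V$ as follows. The arc $\gamma_{ij}$ descends from $\sigma=+\infty$ along a \emph{ray} on which $t=i$ and $s$ is constant. It then moves with $\dot t>0$, and returns to $\sigma=+\infty$ along a ray in $\{t=j\}$. In the $(t,s)$-plane we require that $\gamma_{02}$ lie below the other two arcs, and that $\gamma_{01}$ end above the starting point of $\gamma_{12}$.

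Along a ray, $H\times\gamma_{ij}$ is the Liouville cone over a copy of $H$ in a page. Adjust the Liouville forms of the pages as in \cite{El}; this is realized by a graphical perturbation which fixes the skeleton. The pages and the products of $H$ with the ribbons of the arcs then form a Weinstein hypersurface
\[ F(Y,H)\subset\partial(Y\times\bC). \]
It consists of three copies of $Y$ glued in a cycle along parallel copies of $H$. Its skeleton is the union of the skeleta of the pages and the sets $\Skel H\times\gamma_{ij}$.

When $Y=\bC$ and $H$ is a point, $F(Y,H)$ is the ribbon of a Legendrian knot. Its front consists of the three arcs, joined by three steep segments near $t=0,1,2$. This front has no crossings, and has exactly two cusps, at $t=0$ and $t=2$. So the knot is the standard unknot. Taking products, we identify
\[ F_0:=F(H\times\bC,H)\quad\text{with}\quad H\times T^*S^1\subset\partial(H\times\bC^2). \]
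Either orientation of $S^1$ may be used in this identification.

\begin{lemma}\label{lem:enlarge}
Let $X\cong W\cup_{F_0}(H\times\bC^2)$ be a splitting, and let $(Y,H')$ be a Weinstein pair such that $H\subset H'$ is a Weinstein subdomain. Suppose that the map $H\times1\to W$, with its stable isomorphism of tangent bundles, extends to $Y$. Then there are Weinstein subdomains $F_0\subset F_1\subset F':=F(Y,H')$ with $F_1\simeq(H\times S^1)\cup_{H\times1}Y$, and an embedding $F_1\subset\partial W$ which realizes the extension, such that
\[ X\cong W'\cup_{F'}(Y\times\bC),\qquad W'=W\cup_{F_1}(F'\times\bC). \]
\end{lemma}

\begin{proof}
We have $Y\cong(H\times\bC)\cup_HY$. So $Y$ is obtained from $Y_0=H\times\bC$ by attaching handles away from the parallel copies of $H$. Let $F_1\subset F(Y,H)$ be obtained by keeping one page $Y$ and replacing the other two by $Y_0$. Then $F_1$ is obtained from $F_0$ by attaching the handles of $Y\setminus Y_0$ to one page. By Lemma \ref{lem:hp}(b), the embedding $F_0\subset\partial W$ extends to $F_1$.

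The domain $(Y_0\times\bC)[F_1]$ is obtained from $Y_0\times\bC$ by attaching these handles, multiplied by $\bC$, along the boundary of that page. It is therefore $Y\times\bC$, with $F_1$ embedded as above. By \eqref{eq:assoc}, $X\cong W\cup_{F_1}(Y\times\bC)$. Now apply \eqref{eq:assoc} to $F_1\subset F'\subset\partial(Y\times\bC)$.
\end{proof}

For $Y=H'\times\bC$ the result is again a splitting, and its pushout diagram is the enlargement of Section \ref{sec:A}. Together with Lemma \ref{lem:hp}(a), this shows that every enlargement by finitely many cells of dimension at most $n-2$ is realized by a splitting.

\subsection{Fronts}

We will use the following consequence of the Liouville cone axiom and multi-jet transversality. Let $\Lambda\subset S^*N$ be a compact arboreal Legendrian without boundary, transverse to the vertical distribution. After a generic small contact isotopy, $N\cup\Cone(\Lambda)$ is arboreal. In particular the points of $\Lambda$ over any point of $N$ are then linearly independent covectors.

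\begin{lemma}\label{lem:front}
Let $H$ be a Weinstein domain of dimension $2m$ with positive arboreal skeleton $K$, and let $M$ be an $(m+1)$-manifold. Given a map $a:H\to M$ and a stable isomorphism $\xi_\can\cong a^*TM$, there is, after shrinking $H$, a contact embedding $e:H\times(-\ve,\ve)\to S^*M$ which induces these data up to homotopy, and for which $\nu$ is positive along each $K\times s$.
\end{lemma}

\begin{proof}
Regard $\xi=\xi_\can$ as a Legendrian distribution in the contactization $H\times\bR$. Since $\dim K=m$, the stable isomorphism is represented along $K$ by an isomorphism $A:T(H\times\bR)/\xi\to a^*TM$. Triangulate $K$ compatibly with its strata. We construct a contact immersion $e$ near successive skeleta of the triangulation, with $e^*\nu=\xi$ and $d(\pi\circ e)=A$. At each step we allow a homotopy of $(a,A)$ and an arbitrarily small perturbation of $\xi$.

Let $\tau$ be a simplex, with $e$ given near $\partial\tau$. The map $A$ is injective on $T\tau$, because $\xi$ is transverse to $K$, and $\dim\tau<\dim M$. By the Smale--Hirsch theorem \cite{EM} we may assume that $a|_\tau$ is an immersion with differential $A|_{T\tau}$. The image under $A$ of the contact plane is a co-oriented hyperplane containing $da(T\tau)$. It lifts $a|_\tau$ to an isotropic immersion $\tau\to S^*M$.

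At each point of $\tau$, consider the conformally symplectic isomorphisms of contact planes which extend the differential of this lift, carry $\xi$ to $\nu$, and are compatible with $A$ on the quotients. They form a nonempty affine space, so there is a section extending the one given near $\partial\tau$. The isotropic neighborhood theorem extends $e$ over a neighborhood of $\tau$ with this differential. Then $e^*\nu=\xi$ along $\tau$, and a small perturbation of $\xi$ and $A$ gives the required equalities near $\tau$.

Finally, a generic perturbation makes $e$ injective on $K$, and hence an embedding near $K$.
\end{proof}

\begin{proposition}\label{prop:model}
In Lemma \ref{lem:front}, suppose that $M$ is closed and $K$ has no boundary. Put $N=M\times J$, and let $\nu_N$ be the vertical polarization of $T^*M\times\bC$. After a small perturbation of $e$, the hypersurface $F=F(T^*M,H)$ has the following properties.
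\begin{enumerate}
\item[(a)] Its skeleton $\cK$ is positive arboreal without boundary.
\item[(b)] On $F$ we have $\xi_\can-\nu_N\simeq\mu\circ\theta$. Here $\theta:F\to S^1$ is constant on the pages, factors through the projection to $\gamma_{ij}$ on $H\times\gamma_{ij}$, and has degree $\pm1$ on the triangle $\gamma_{01}+\gamma_{12}-\gamma_{02}$.
\item[(c)] After a small contact isotopy of $F$, the skeleton $N\cup\Cone(\cK)$ of the pair $(T^*M\times\bC,F)$ is arboreal.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Perturb $e$ so that the two parallel copies of $K$ attached to each page are jointly generic. In a page, $\cK$ is the union of $M$ and the cones over these copies. This is arboreal, and it is positive because $\nu$ is positive along them. Elsewhere $\cK$ is the product of $K$ and an interval.

(b) On each page, $\nu_N$ is the vertical distribution of $T^*M$. On $K\times\gamma_{ij}$ it is $\nu\oplus\bR\partial_\sigma$, and along the rays $\partial_\sigma$ is tangent to $\gamma_{ij}$.

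Over the copies of $M$ and the rays, choose a field $q$ of positive semidefinite forms on $\nu_N$. We take $q$ to be definite and constant along the cotangent fibres near $M$, positive on $\partial_\sigma$ along the rays, and with kernel $\nu$ at the finite ends of the rays. For small $\delta>0$ the graph of $\delta q$ is positive. Along $M$ this holds by definition. Along the rays the graph is transverse to $\cK$, and its reduction along $\partial_\sigma$ is $O(\delta)$-close to $\nu$; by homogeneity this is uniform up to $M$.

At the finite end of each ray the graph is $\nu\oplus\ell$. Here $\ell$ is a line in the $(t,\sigma)$-plane, obtained from $\bR\partial_\sigma$ by a small rotation, in the same sense for all six rays. Extend over the rest of each arc by $\nu\oplus\ell$, with $\ell$ transverse to the arc. The result is positive, so it is $\xi_\can$.

As $t$ increases along an arc, its tangent vector turns from $-\partial_\sigma$ through the half-plane $\dot t>0$ to $\partial_\sigma$. The line $\ell$ never crosses the tangent line, so it also makes a half-turn. Thus each arc contributes the same loop $\mu^{\pm1}$, and the triangle receives degree $\pm(1+1-1)$.

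(c) It suffices to make $\cK\subset S^*N$ transverse to $\nu_N$. It is already transverse along the copies of $M$, and wherever $\dot t\neq0$. So we need only deal with the rays.

Work near the $j$th page, in the chart $\{\sigma=1\}=T^*M\times\bR$ with contact form $p\,dx+dt$. View $e$ as a map to $T^*M$ with $e^*(p\,dx)=\lambda_H+ds$. An end of $K\times\gamma$ is parametrized by
\[ (k,r)\mapsto\big(r\,e(k,s(r)),\,t(r)\big),\qquad 0\leq r\leq r_1,\qquad t'=-rs'. \]
Here $s'=0$ on $[0,r_0]$, while $s'$ is nonzero on $(r_0,r_1]$.

Choose a fibrewise quadratic form $h$ on $T^*M$ whose sign on $e(K,s(0))$ is the sign of $s'$ on $(r_0,r_1]$, for both ends in this page. Such a form exists near each point of $M$, because the covectors involved are linearly independent. It exists globally by a partition of unity. Take $r_1$ close enough to $r_0$ that these signs persist on $e(K,s(r))$.

Apply the time $\delta$ flow of the contact Hamiltonian $h$, cut off outside a neighborhood of $M$ and of the two ends. It fixes $M$, and near the ends it covers the Hamiltonian flow $\Phi_\delta$ of $h$. Since $\Phi_\delta(rp)=r\Phi_{\delta r}(p)$, the perturbed end projects to $M$ by
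\[ x_\delta(k,r)=\pi\,\Phi_{\delta r}\big(e(k,s(r))\big). \]
On each smooth piece of $K$, up to its boundary, $\partial_kx_\delta$ is $O(\delta)$-close to an isomorphism onto $\ker e(k,s)$. Also
\[ \partial_rx_\delta=s'\,\partial_s(\pi e)+\delta\,\partial_ph+O(\delta^2+\delta|s'|). \]
Pairing with the covector $e(k,s)$, we find that the Jacobian of $x_\delta$ is a nonzero multiple of
\[ s'+2\delta\,h(e(k,s))+O(\delta^2+\delta|s'|). \]
The first two terms do not have opposite signs, so this is nonzero for small $\delta>0$. Hence the ends become transverse to $\nu_N$. On the rest of $\cK$ transversality persists, being an open condition.
\end{proof}

\subsection{Existence of arboreal skeleta}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity is Theorem \ref{thm:nec}. For sufficiency, let $(\overline W,M)$ be an $\cA$-structure.

\emph{Step 1: a splitting which sees $M$.} By Proposition \ref{prop:split} there is a splitting with a map of presentations $(W,H)\to(\overline W,M)$. Write $a:H\to M$ for its second component. By Lemma \ref{lem:conn} and the observation after Lemma \ref{lem:enlarge}, we may assume that $W\to\overline W$ is $(n-1)$-connected.

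The mapping cylinder of $a$ has relative dimension at most $n-1$, up to homotopy. So $M\times1\to\overline W$ lifts to a map $b:M\to W$ such that $b\circ a$ is homotopic to $H\times1\to W$.

Pull back the stable polarizations from $(\overline W,M)$. We obtain $\xi$ on $W$ and $\xi_H$ on $H\times\bC^2$, which differ by $\mu$ on $H\times S^1$. We also obtain a stable isomorphism $b^*\xi\cong TM$, which restricts to $\xi_H\cong a^*TM$.

\emph{Step 2: a front for $H$.} By Theorem \ref{thm:AGEN} we may assume that $H$ has a positive arboreal skeleton $K$, with smooth boundary $B$ and canonical polarization $\xi_H$. The double $H'=H\cup_{T^*B}H$ contains $H$ as a Weinstein subdomain. Its skeleton $K\cup_BK$ is positive and has no boundary.

As a real bundle, the canonical polarization of $H'$ is obtained from two copies of $\xi_H$ by reflecting a trivial line along $B$. Stably it is therefore the pullback of $\xi_H$ under the fold map $H'\to H$. So $a$ and the isomorphism $\xi_H\cong a^*TM$ extend to $H'$. Lemma \ref{lem:front} gives an embedding $H'\subset S^*M$ along which $\nu$ is positive.

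\emph{Step 3: cutting out $T^*M\times\bC$.} Let $Y=T^*M$. The map $Y\to M\xrightarrow{b}W$ is covered by the complexification of $TM\cong b^*\xi$. By Step 2, these data extend those of $H\times1\to W$. Lemma \ref{lem:enlarge} gives
\[ X\cong W'\cup_{F'}(T^*M\times\bC),\qquad F'=F(T^*M,H'), \]
where $W'$ is the homotopy pushout of $W\leftarrow F_1\to F'$. By Proposition \ref{prop:model}, $F'$ has a positive arboreal skeleton without boundary, and the pair $(T^*M\times\bC,F')$ has an arboreal skeleton.

\emph{Step 4: polarizing the rest.} We compare $\xi$ and the canonical polarization $\xi_\can$ of $F'$ on
\[ F_1\simeq(H\times S^1)\cup_{H\times1}Y. \]
By construction, $\xi-\nu_N$ is null on $Y$. It equals $\mu$ on $H\times S^1$, because $\nu_N$ restricts to $\xi_H$ on $H\times\bC^2$. By Proposition \ref{prop:model}(b), the same two statements hold for $\xi_\can-\nu_N$, provided that $F_0$ was identified with $H\times T^*S^1$ using the appropriate orientation of $S^1$.

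Since $H\times1$ is a retract of $H\times S^1$, the Mayer--Vietoris sequence shows that a map $F_1\to U/O$ is determined up to homotopy by these two restrictions. So $\xi\simeq\xi_\can$ on $F_1$. They glue to a stable polarization of $W'$, and hence give a polarization which is canonical on $F'$.

By Theorem \ref{thm:AGEN}, the pair $(W',F')$ has an arboreal skeleton after a homotopy fixed near $F'$. Its union with the skeleton of $(T^*M\times\bC,F')$ is an arboreal skeleton for $X$.
\end{proof}

\section{Examples}\label{sec:ex}

Corollary \ref{cor:obs} follows from Theorem \ref{thm:nec} and Proposition \ref{prop:obs}. We turn to the other applications.

\subsection{Low dimensions and the stable range}

\begin{proof}[Proof of Corollary \ref{cor:exist}]
(a) Suppose that $\kappa$ factors through $\iota$. Lemma \ref{lem:transv} gives a presentation with $2\dim H\leq n-1$. In this range $H$ is homotopy equivalent to a compact $(n-1)$-manifold with any prescribed stable tangent bundle. To see this, attach one handle for each cell: the Smale--Hirsch theorem gives framed immersions of the attaching spheres, and these are generically embedded. Now apply Lemma \ref{lem:factor} and Theorem \ref{thm:main}.

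(b) By Bott periodicity $B(U/O)\simeq\Omega^\infty\Sigma^2ko$. Its homotopy groups in degrees $2,3,4$ are $\bZ,\bZ/2,\bZ/2$. They are generated by $\iota$, $\iota\eta$ and $\iota\eta^2$, where $\eta$ is the Hopf map. So $\iota$ is $3$-connected, and $\kappa$ factors through it when $n\leq3$. Apply (a) with $d=n$.

(c) The map $\kappa$ factors through the quotient of a $4$-complex by its $3$-skeleton. On each $4$-cell it is either constant or equal to $\iota\eta^2$. A regular fibre of $\eta^2:S^4\to S^2$ is a torus. So there is a defect presentation in which $H$ is a union of tori $T$, lying in distinct $4$-cells.

On $T\times S^1$ the real bundle $\xi$ is stably the sum of $\xi|_T$ and the M\"obius bundle. Hence $w_3(\xi)[T\times S^1]=w_2(\xi)[T]$. But $T\times S^1$ is homologous in $W$ to the boundary of the cell, and every real bundle on $S^3$ is trivial. So $w_2(\xi|_T)=0$, and $\xi|_T$ is stably a line bundle. The disc bundle of this line bundle is a $3$-manifold homotopy equivalent to $T$, with stable tangent bundle $\xi|_T$. Apply Lemma \ref{lem:factor} and Theorem \ref{thm:main}.
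\end{proof}

\subsection{No tangential structure characterizes arborealizability}

\begin{proof}[Proof of Theorem \ref{thm:notang}]
By Lemma \ref{lem:hp}(a) there are Weinstein manifolds $X\simeq S^2$ and $X'\simeq S^2\times\Sigma^{n-8}\bP^3$ of dimension $2n$ whose tangent bundles are stably $\mathcal O(1)$ and its pullback. Let $g$ be the projection. In this range of dimensions the stable isomorphism $g^*TX\cong TX'$ comes from a genuine one. The manifold $X$ is arborealizable by Corollary \ref{cor:exist}(a).

Let $x\in H^{n-6}(X';\bZ/3)$ be the suspension of the hyperplane class of $\bP^3$. Then $2c_1\cup P^1x\neq0$, where $P^1$ is the Steenrod power. Suppose that $X'$ had an $\cA$-structure with manifold $M$. Then $p_1(M)=-c_2(X')|_M=0$.

On the orientation cover of $M$, every $y\in H^1(\,\cdot\,;\bZ/3)$ satisfies $P^1y=0$. The mod $3$ Wu formula \cite{Hi} gives
\[ P^1x\cup y=P^1(x\cup y)=\pm p_1\cup x\cup y=0. \]
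By Poincar\'e duality $P^1x$ vanishes on the orientation cover, and by the transfer it vanishes on $M$. This contradicts Proposition \ref{prop:obs}.
\end{proof}

\subsection{Divisor complements}

Let $X$ be the complement of a smooth hypersurface of degree $d$ in $\bP^n$, with $n\geq2$. Its universal cover is the Milnor fibre of the defining polynomial, which is $(n-1)$-connected. So $X\to B\bZ/d$ is $n$-connected, and is injective on cohomology in degrees at most $n$. The bundle $L=\mathcal O(1)$ is pulled back from $B\bZ/d$, and $TX\oplus\bC=(n+1)L$.

For $n=4$ and $d=3$ we get $2c_1(X)^2=50\,c_1(L)^2\neq0$. This proves the claim in Example \ref{ex:cubic}.

\begin{proof}[Proof of Theorem \ref{thm:div}]
Here $d=n+1$ and $c_1(X)=0$. The cases $d\leq4$ follow from Corollary \ref{cor:exist}(b), so let $d>4$. The lens space $S^{2m+1}/(\bZ/d)$ has $K$-theory
\[ R_m=\bZ[x]/(x^{m+1},L^d-1),\qquad x=L-1; \]
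see \cite{At}. Over $B\bZ/d$, this lens space maps to $X$ if $2m+1\leq n$, and $X$ maps to it if $2m+1\geq n$.

Suppose that an odd prime $p$ divides $d$, and that $d\geq3p$. Then $2p\leq n$, and $d$ does not divide $2\binom dp$. So $2c_p(X)\neq0$, and $X$ is not arborealizable. This case also follows from \cite{AGLW}.

Suppose that $d=2^a\geq16$ and that $X$ is arborealizable. By Corollary \ref{cor:obs} we have $d(L^2-1)=0$ in $R_5$. Hence the power series
\[ \frac{d(L^2-1)}{L^d-1}=2\prod_{j=1}^{a-1}\frac{2}{1+L^{2^j}}\in\mathbf Q[[x]] \]
has integer coefficients in degrees at most $4$. The factor with $j=1$ is $1-x+\frac12x^2-\frac14x^4+\cdots$. The product of the other factors has constant term $1$, integer coefficients in degrees at most $3$, and a coefficient in $\frac12\bZ$ in degree $4$. So the coefficient of $x^4$ in the whole series lies in $\frac12+\bZ$, which is a contradiction.

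The remaining cases are $d=8$, and $d=p$ or $2p$ for an odd prime $p$. In each we show that $d(L-1)$ is the complexification of a real class, so that $X$ is polarizable. For $d=8$, the ring $R_3$ has the relations $8x^3=0$, $8x^2=-28x^3$ and $8x=-28x^2$. They give
\[ 8x=12(x^2-x^3)=12(L+\overline L-2). \]
For $d=p$ or $2p$, work in $R_{p-1}$. Write $L=(1+y)(1+z)$, where $1+y$ is a line bundle of order $p$ and $1+z$ is the complexification of a real line bundle. From $(1+y)^p=1$ and $y^p=0$ we get $py=0$. The class $z$ is killed by a power of $2$, so $yz=0$. Hence $d(L-1)=dz$.
\end{proof}

We end with two questions which Theorem \ref{thm:main} reduces to topology, but which we have not settled.

\begin{question}
Is every Weinstein manifold of dimension eight with $2c_1^2=0$ arborealizable? Does Theorem \ref{thm:notang} hold for $4\leq n\leq7$?
\end{question}

\end{document}
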